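\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Zero-Cycles in the Tsen--Lang Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ have transcendence degree $i\geq 1$ over an algebraically closed field. We prove that if $X\subset\PP^n_K$ is defined by forms of degrees $d_1,\dots,d_r$ with $\sum d_j^i\leq n$, then the degree map $\CH_0(X)\to\ZZ$ is an isomorphism. The bound is optimal, and $X$ may be singular. We deduce versions over Laurent series fields, PAC fields and finite fields. We also show that over local and global fields the degree map fails to be injective for some smooth Fano hypersurfaces of degree $d$ in about $d^2$ variables.

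Three ingredients enter the proof of the main theorem:
\begin{enumerate}
\item The scheme of solutions of bounded height, which is connected for dimension reasons.
\item Rational chain connectedness of Fano varieties.
\item Divisibility of the Jacobian of a curve.
\end{enumerate}
\end{abstract}

\maketitle

\section{Summary}\label{sec-sum}

\subsection{Brief Summary}
Fields have arbitrary characteristic unless we say otherwise.

A closed subscheme $X\subset\PP^n_K$ has \emph{type} $(d_1,\dots,d_r)$ if it is the zero scheme of $r$ forms of positive degrees $d_1,\dots,d_r$. We do not ask that $X$ be smooth, reduced, or of codimension $r$.

\begin{thm}\label{thm-main}
Let $k$ be algebraically closed, let $i\geq 1$, and let $K$ be a field of transcendence degree at most $i$ over $k$. If $X\subset\PP^n_K$ has type $(d_1,\dots,d_r)$ and
\begin{equation}\label{eq-TL}
d_1^i+\dots+d_r^i\leq n,
\end{equation}
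then $\deg:\CH_0(X)\to\ZZ$ is an isomorphism.
\end{thm}

Inequality (\ref{eq-TL}) is the condition under which the theorem of Tsen, Lang and Nagata \cite{L,N} provides a rational point. For $i=1$ it includes every Fano complete intersection over the function field of a curve.

The proof goes as follows. The points of $X(K)$ of bounded height are parametrized by a projective $k$-scheme $Q$. Counting equations shows that $Q$ is nonempty, and the same count shows that it is connected. Any two rational points of $X$ are therefore linked by a chain of curves which are defined over $k$, and the links are $k$-points of these curves.

We have no control over the genus of the curves. However, the Jacobian of each one has a divisible group of $k$-points, while the image of this group in $\CH_0(X)$ has finite exponent. So the image is zero.

\subsection{Detailed Summary}
Section~\ref{sec-rigid} contains the divisibility argument. In Section~\ref{sec-height} we construct $Q$ and prove Theorem~\ref{thm-main}. The next two sections carry the theorem over to other fields. Recall that a field is \emph{PAC} if every geometrically integral variety over it has a rational point.

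\begin{thm}\label{thm-other}
Let $X\subset\PP^n_K$ have type $(d_1,\dots,d_r)$. The degree map $\CH_0(X)\to\ZZ$ is an isomorphism in each of the following cases.
\begin{enumerate}
\item $K=k((t))$ with $k$ algebraically closed of characteristic $0$, the scheme $X$ is smooth, and $\sum d_j\leq n$.
\item $K$ has transcendence degree at most $i\geq 0$ over a perfect PAC field which contains an algebraically closed field, and $\sum d_j^{i+1}\leq n$.
\item $K=\FF_{p^a}$ and $\sum d_j\leq n$, where $p$ is any prime and $a$ is divisible by a certain positive integer $a_n$ depending only on $n$.
\end{enumerate}
\end{thm}

For (1) we approximate a regular model of $X$ by one with algebraic coefficients, and we apply a theorem of Saito and Sato. For (2) we lower the transcendence degree of the field of definition by Bertini's theorem. Case (3) follows from (2) by taking an ultraproduct.

In Section~\ref{sec-nonvan} we turn to examples. When $n=d^i-1$ and $d$ is a prime power, there are hypersurfaces of degree $d$ over $k(t_1,\dots,t_i)$ with no zero-cycle of degree $1$. In this sense (\ref{eq-TL}) is optimal. The next theorem says that injectivity alone already requires nearly as many variables.

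\begin{thm}\label{thm-examples}
Let $e>1$ be a power of a prime $\ell$, and let $d>e$ and $n\geq 2$. Suppose that either
\begin{enumerate}
\item $K=k(t_1,\dots,t_i)$ with $k$ algebraically closed, $i\geq 1$ and $n\leq e^i$, or
\item $K$ is a global field or a nonarchimedean local field, and $n\leq e^2$.
\end{enumerate}
Then there are a smooth hypersurface $X\subset\PP^n_K$ of degree $d$ and points $x,y\in X(K)$ such that $[x]-[y]$ is nonzero in $\CH_0(X)/\ell$.
\end{thm}

One can take $e=d-1$ whenever this is a prime power. Thus over every $\QQ_p$ there are smooth Fano hypersurfaces of arbitrarily large dimension and index which carry nonzero classes of degree $0$. For instance there are such quartics in each dimension from $3$ to $8$. The results above suggest that $\sum d_j^2\leq n$ is the right condition over nonarchimedean local fields and global function fields. We do not prove this, and we do not know whether the condition on $a$ in Theorem~\ref{thm-other}(3) is needed.

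Whether zero-cycles of degree $0$ vanish on rationally connected varieties over $\CC(t)$ and $\CC((t))$ is among the questions discussed by Colliot-Th\'el\`ene in \cite{CT}. Theorems~\ref{thm-main} and~\ref{thm-other}(1) answer it for all Fano complete intersections. Pirutka \cite{P} treated smooth complete intersections with $\sum d_j^2\leq n+1$ over these fields, where she proved the stronger statement that $R$-equivalence is trivial. For general $i$, joining two points by two lines gives a bound of order $\sum d_j^{i+1}$. Tian \cite{T} treated rationally connected threefolds over $\CC((t))$, and higher dimensions conditionally on the Tate conjecture for surfaces. For smooth $X$, Theorem~\ref{thm-other}(3) holds over every finite field by Kato and Saito \cite{KS}; the point of (3) is that $X$ may be singular. Over $p$-adic fields, Madore \cite{M} proved vanishing for smooth cubic hypersurfaces of dimension at least $10$.

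Several of our tools come from elsewhere. Tian and Zong \cite{TZ} used the connectedness of a scheme like $Q$, for a constant variety and $K=k(t)$, to study one-cycles on Fano complete intersections. Playing divisibility against finite exponent is the mechanism of Suslin's rigidity theorem \cite{Su}. The use of \cite{SS} over Laurent series fields follows Esnault and Wittenberg \cite{EW}, and the passage from function fields of curves to PAC fields is Starr's \cite{St}.

\subsection{Notation}\label{subsec-not}
We write $A_0(X)$ for the kernel of the degree map, and $[x]$ for the class of a point $x$. The forms defining $X$ are $F_1,\dots,F_r$.

Suppose that some $d_j$ equals $1$. If $F_j=0$ we discard it, and otherwise we replace $\PP^n$ by the hyperplane $F_j=0$. Either step preserves the inequalities above, and the case $r=0$ is trivial. So in Sections~\ref{sec-rigid} to~\ref{sec-pac} we assume that $r\geq 1$ and that every $d_j\geq 2$. In particular $\sum d_j\leq n$ implies $r\leq n-1$.

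\section{Torsion and Rigidity}\label{sec-rigid}

In this section we reduce the problem to one about rational points. We then show that the class of a rational point does not change when the point moves in a family parametrized by a curve over an algebraically closed subfield.

\begin{defn}
For a projective $K$-scheme $X$, we say that $\cP(X)$ holds if $X(K)$ is nonempty and all of its points have the same class in $\CH_0(X)$.
\end{defn}

\begin{lem}\label{lem-reduce}
If $\cP(X_L)$ holds for every finite extension $L/K$, then $\deg:\CH_0(X)\to\ZZ$ is an isomorphism.
\end{lem}

\begin{proof}
Fix $x_0\in X(K)$. A closed point $z$ with residue field $L$ determines a point of $X(L)$, which has the same class as $x_0$ on $X_L$. Pushing forward gives $[z]=\deg(z)[x_0]$.
\end{proof}

\begin{lem}\label{lem-spec}
Let $A$ be a regular local ring with fraction field $L$ and residue field $K$, and let $\cX$ be a projective $A$-scheme. There is a homomorphism
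\begin{equation}
\CH_0(\cX_L)\longrightarrow\CH_0(\cX_K)
\end{equation}
which sends $[s_L]$ to $[s_K]$ for every $s\in\cX(A)$. If $\cX(L)$ is nonempty, so is $\cX(K)$.
\end{lem}

\begin{proof}
For a discrete valuation ring, the first statement is the specialization map of \cite[Section 20.3]{F} and the second is the valuative criterion. In general, let $u$ be part of a regular system of parameters. Apply this case to $A_{(u)}$, and then apply induction on the dimension to $A/uA$.
\end{proof}

\begin{lem}\label{lem-torsion}
Let $K$ be any field, and let $X\subset\PP^n_K$ have type $(d_1,\dots,d_r)$ with $\sum d_j\leq n$. For $x,y\in X(K)$ the class $[x]-[y]$ is torsion.
\end{lem}

\begin{proof}
A class which vanishes over an algebraic closure vanishes over a finite extension, and so it is torsion. We may therefore assume that $K$ is algebraically closed, and that $x\neq y$.

Let $I$ parametrize the tuples $(F'_1,\dots,F'_r,x',y')$, where $x'\neq y'$ are points of $\PP^n$ and $F'_j$ is a form of degree $d_j$ vanishing at both. This is a vector bundle over the complement of the diagonal in $\PP^n\times\PP^n$, so it is smooth and irreducible. Since $r\leq n-1$, it surjects onto the space of all tuples of forms. The scheme defined by the generic point of $I$ is thus a smooth Fano complete intersection of positive dimension. Such a variety is geometrically rationally chain connected in every characteristic \cite[Theorem V.2.13]{K}. Hence the difference of its two marked points is torsion. Now apply Lemma~\ref{lem-spec} to the local ring of $I$ at $(F_1,\dots,F_r,x,y)$.
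\end{proof}

The rest of the paper relies on the next proposition.

\begin{prop}\label{prop-rigid}
Let $X$ be as in Lemma~\ref{lem-torsion}, and let $k\subset K$ be an algebraically closed subfield. Let $B$ be a smooth connected projective curve over $k$, and let $f:B_K\to X$ be a $K$-morphism. Then the class $[f(b)]\in\CH_0(X)$ is independent of $b\in B(k)$.
\end{prop}

\begin{proof}
Fix $b_0\in B(k)$, and let $\eta$ be the generic point of $B_K$, with residue field $L$. By Lemma~\ref{lem-torsion}, some integer $m>0$ kills $[f(\eta)]-[f(b_0)]$ in $\CH_0(X_L)$. Specializing along the local ring of $B_K$ at $b$ gives
\begin{equation}
m\bigl([f(b)]-[f(b_0)]\bigr)=0\qquad\text{for all }b\in B(k).
\end{equation}
The differences $b-b_0$ generate $\operatorname{Pic}^0(B)(k)$. So $m$ kills the image of
\begin{equation}
\operatorname{Pic}^0(B)(k)\longrightarrow\CH_0(B_K)\xrightarrow{\ f_*\ }\CH_0(X).
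\end{equation}
The source is the group of points of an abelian variety over an algebraically closed field. It is divisible, also by the characteristic, and therefore the image is zero.
\end{proof}

\section{Solutions of Bounded Height}\label{sec-height}

To apply Proposition~\ref{prop-rigid} we need curves over $k$ which join two given rational points. We find them in the parameter space of Tsen and Lang. Throughout this section $k$, $K$ and $X$ are as in Theorem~\ref{thm-main}.

Let $W\subset K$ be a finite-dimensional $k$-subspace which contains $1$ and the coefficients of the $F_j$. For $e\geq 1$, let $W_e$ be the span of all products of $e$ elements of $W$, and put $h(e)=\dim_kW_e$. Thus $W\subset W_e$. Evaluating $F_j$ gives a map
\begin{equation}
W_e^{\oplus(n+1)}\longrightarrow W_{d_je+1},
\end{equation}
whose $h(d_je+1)$ components are forms of degree $d_j$ over $k$.

\begin{defn}
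Define $Q_e$ to be the common zero scheme of these components, for $j=1,\dots,r$, in the projective space of lines in the $k$-vector space $W_e^{\oplus(n+1)}$.
\end{defn}

A point $u\in Q_e(k)$ is represented by a nonzero vector of $K^{n+1}$ on which all the $F_j$ vanish. We denote the resulting point of $X(K)$ by $x(u)$.

\begin{lem}\label{lem-conn}
For large $e$, the scheme $Q_e$ is nonempty and connected.
\end{lem}

\begin{proof}
A closed subset of $\PP^M_k$ defined by at most $M-1$ forms is nonempty and connected. Indeed, this holds for complete intersections \cite[Exercise III.5.5]{H}. The general case follows from Zariski's connectedness theorem, applied to the universal zero scheme over the affine space of tuples of forms: that scheme is integral, and its geometric generic fiber is connected. So it suffices to show that
\begin{equation}\label{eq-count}
(n+1)h(e)-\sum_{j=1}^r h(d_je+1)\geq 2.
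\end{equation}

The function $h$ is the Hilbert function of the graded domain $k[WT]\subset K[T]$, where $T$ is a variable of degree $1$. The associated projective variety has function field $k(W)$, so its dimension $\delta$ is at most $i$. If $\delta=0$, then $W=k$ and (\ref{eq-count}) says that $r\leq n-1$. If $\delta\geq 1$, then $h(e)=ce^\delta+O(e^{\delta-1})$ with $c>0$, and the left side of (\ref{eq-count}) is
\begin{equation}
c\Bigl(n+1-\sum_j d_j^\delta\Bigr)e^\delta+O(e^{\delta-1}).
\end{equation}
By (\ref{eq-TL}) this tends to infinity.
\end{proof}

\begin{lem}\label{lem-curve}
Let $B$ be a smooth connected projective curve over $k$, and let $u:B\to Q_e$ be a morphism. There is a $K$-morphism $f:B_K\to X$ such that $f(b)=x(u(b))$ for every $b\in B(k)$.
\end{lem}

\begin{proof}
The morphism $u$ is given by a line bundle $\cL$ and an element of
\begin{equation}
H^0(B,\cL)\otimes_k W_e^{\oplus(n+1)}\ \subset\ H^0(B_K,\cL_K)^{\oplus(n+1)}.
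\end{equation}
Write this element as $(s_0,\dots,s_n)$. Its value at $b\in B(k)$ is a nonzero vector representing $x(u(b))$. The section $F_j(s_0,\dots,s_n)$ of $\cL_K^{\otimes d_j}$ then vanishes at infinitely many points, so it is zero. The $s_\nu$ therefore define a morphism to $X$ on an open subset of $B_K$ which contains $B(k)$. It extends to $B_K$ because $X$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The hypotheses are preserved by finite extension of $K$, so by Lemma~\ref{lem-reduce} it is enough to prove $\cP(X)$. Lemma~\ref{lem-conn} shows that $X(K)$ is nonempty.

Given $y,y'\in X(K)$, enlarge $W$ so that it contains homogeneous coordinates of both points, and choose $e$ as in Lemma~\ref{lem-conn}. Then $y=x(u)$ and $y'=x(u')$ for some $u,u'\in Q_e(k)$. Two closed points of a connected projective $k$-scheme are joined by a chain of irreducible curves. Apply Lemma~\ref{lem-curve} and Proposition~\ref{prop-rigid} to the normalization of each curve in such a chain. This gives $[y]=[y']$.
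\end{proof}

\section{Laurent Series Fields}\label{sec-laurent}

The field $k((t))$ has infinite transcendence degree over $k$, so the previous section does not apply to it directly. Here we reduce to the subfield of algebraic power series. Let $k$ be algebraically closed of characteristic $0$, put $R=k[[t]]$, and let $K=k((t))$.

A \emph{good model} is an integral regular scheme $\cX$, flat and projective over $R$, whose reduced special fiber $Y_1\cup\dots\cup Y_s$ has simple normal crossings. We use the following case of the theorem of Saito and Sato.

\begin{thm}[\cite{SS}; see also \cite{EW}]\label{thm-SS}
For a good model $\cX$ and an integer $m>0$, intersection with $Y_1,\dots,Y_s$ gives an isomorphism $\CH_1(\cX)/m\to(\ZZ/m)^s$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-other}(1)]
A finite extension of $K$ is again a Laurent series field, so it suffices to prove $\cP(X)$. There is a point $x_0\in X(K)$ by \cite{L,N}. The scheme $X$ is smooth and geometrically connected, hence integral.

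First we check that $A_0(X)$ has finite exponent. By Lemma~\ref{lem-torsion}, some $m>0$ kills the difference of the generic point and $x_0$ in $\CH_0(X_{K(X)})$. For a closed point $z$, specialize along $\OO_{X,z}$ and push forward to $X$. This shows that $m$ kills $[z]-\deg(z)[x_0]$, and so $mA_0(X)=0$.

Let $x,y\in X(K)$. By resolution of singularities there is a good model $\cX$ with generic fiber $X$. The two points extend to sections $\bar x$ and $\bar y$. We claim that there is a $1$-cycle $\Gamma$, supported on the special fiber, such that
\begin{equation}\label{eq-vertical}
(\bar x-\bar y-\Gamma)\cdot Y_a=0\qquad(a=1,\dots,s).
\end{equation}
Granting this, Theorem~\ref{thm-SS} shows that $\bar x-\bar y-\Gamma$ is divisible by $m$. Restricting to $X$, we obtain $[x]-[y]\in mA_0(X)=0$.

To prove the claim, choose a finitely generated $k[t]$-subalgebra $A\subset R$ over which the following are defined: the forms $F_j$, after clearing denominators; the scheme $\cX$, as a flat projective scheme; the two sections; and, over $A[1/t]$, the isomorphism of this scheme with the zero scheme of the $F_j$. Let $R'$ be the henselization of $k[t]$ at $(t)$. By Greenberg's approximation theorem \cite{G}, there is a $k[t]$-homomorphism $A\to R'$ which agrees modulo $t^2$ with the inclusion of $A$ in $R$.

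Base change gives a flat projective $R'$-scheme $\cX'$ with sections $\bar x'$ and $\bar y'$. Modulo $t^2$ these agree with $\cX$, $\bar x$ and $\bar y$. At each closed point, $\cX$ and $\cX'$ have the same dimension and the same embedding dimension, so $\cX'$ is regular. Its generic fiber has type $(d_1,\dots,d_r)$ over a field of transcendence degree $1$ over $k$. By Theorem~\ref{thm-main} and the localization sequence, $\bar x'-\bar y'$ is rationally equivalent on $\cX'$ to a cycle $\Gamma$ on the special fiber. In particular (\ref{eq-vertical}) holds on $\cX'$.

It remains to see that the intersection numbers on the two models agree. A section of a regular model meets exactly one component of the special fiber, with intersection number $1$. So its intersection numbers are determined by its closed point. For a curve $C\subset Y_b$ and $a\neq b$, the number $C\cdot Y_a$ is the degree on $C$ of $\OO_{Y_b}(Y_a\cap Y_b)$. Finally, $C\cdot Y_b$ is determined by the fact that $C$ has degree zero against the whole special fiber. All of these depend only on the special fiber, which proves the claim.
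\end{proof}

\section{PAC Fields and Finite Fields}\label{sec-pac}

In this section a PAC field takes the place of one of the variables in Theorem~\ref{thm-main}. The following lemma is a field-theoretic form of the Bertini argument in \cite{St}.

\begin{lem}\label{lem-bertini}
Let $\kappa$ be algebraically closed, and let $L/\kappa$ be finitely generated with transcendence basis $u_1,\dots,u_s$, where $s\geq 2$. Let $a_2,\dots,a_s$ be indeterminates over $L$, and put $b_j=u_j-a_ju_1$. Let $\kappa'$ be the algebraic closure of $\kappa(a,b)$ in an algebraically closed field containing $L(a)$. Then $L\kappa'$ has transcendence degree $1$ over $\kappa'$, and $L$ is separably closed in $L\kappa'$.
\end{lem}

\begin{proof}
The first statement follows from the equality $\kappa(u,a)=\kappa(u_1,a,b)$.

Let $L'/L$ be finite and separable. Choose a $\kappa$-variety $T$ with function field $L'$ on which the $u_j$ define a finite morphism to $\AAA^s$. The equations $u_j=a_ju_1+b_j$ define the generic line in $\AAA^s$. By Bertini's irreducibility theorem, valid in all characteristics \cite[Part I, Section 6]{J}, its preimage in $T$ is geometrically irreducible over $\kappa(a,b)$. The function field of this preimage is $L'(a)$. Thus the ring
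\begin{equation}
L'(a)\otimes_{\kappa(a,b)}\kappa'
\end{equation}
has just one prime ideal. So does its quotient $L'\otimes_L L\kappa'$. If $L'$ embeds in $L\kappa'$ over $L$, this forces $L'=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-other}(2)]
Let $k\subset K$ be the perfect PAC field, and let $\kappa\subset k$ be algebraically closed. As before we need only prove $\cP(X)$. We treat the existence of a rational point and the equality $[x]=[y]$ of two given points together.

Choose a subfield $K_0\subset K$, finitely generated over $\kappa$, over which $X$ and the given points are defined. Enlarging $K_0$, we may assume that it has transcendence degree at most $i$ over a subfield $L\subset k$ which is finitely generated over $\kappa$. If $L$ has transcendence degree at most $1$ over $\kappa$, then Theorem~\ref{thm-main} applies to $K_0$, and we are done.

Otherwise apply Lemma~\ref{lem-bertini}, taking $a_2,\dots,a_s$ to be indeterminates over $K$. The field $K_0\kappa'$ has transcendence degree at most $i+1$ over $\kappa'$. By Theorem~\ref{thm-main}, the desired conclusion holds over $K\kappa'$. It then holds over $K\kappa''$ for some finite extension $\kappa''$ of $\kappa(a,b)$.

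Put $E=L\kappa''$, and let $V$ be an $L$-variety with function field $E$. By the lemma, $V$ is geometrically irreducible. As $k$ is perfect, $V'=(V_k)_{\mathrm{red}}$ is geometrically integral. The fields $E$ and $K$ are algebraically independent over $L$, so the function field of $V'_K$ is $KE=K\kappa''$. Since $k$ is PAC, the smooth locus of $V'$ has a $k$-point. The local ring of $V'_K$ at this point is a regular $K$-algebra with fraction field $K\kappa''$ and residue field $K$. Lemma~\ref{lem-spec} now gives the conclusion over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-other}(3)]
Rational points exist by the Chevalley--Warning theorem. Fix $n$ and suppose that no integer $a_n$ works. By Lemma~\ref{lem-reduce}, for each $\nu\geq 1$ there are a finite field $K_\nu$, of degree divisible by $\nu!$ over its prime field, a scheme $X_\nu\subset\PP^n_{K_\nu}$ with $\sum d_j\leq n$, and rational points $x_\nu,y_\nu$ with different classes. There are only finitely many types, so after passing to a subsequence we may assume that the type is fixed.

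Let $k$ be a nonprincipal ultraproduct of the $K_\nu$. It is perfect, and it is PAC by \cite{A}. Any fixed monic polynomial over $\ZZ$ splits in $K_\nu$ for large $\nu$, so $k$ contains the algebraic closure of its prime field. The data define $X\subset\PP^n_k$ and $x,y\in X(k)$. By case (2), with $i=0$, we have $[x]=[y]$.

This equality holds over the fraction field of some finitely generated subring $A\subset k$. We may assume that $A$ contains the coefficients of the forms, that $x$ and $y$ are $A$-points, and, after inverting an element, that $A$ is regular. Since $A$ is finitely presented, its inclusion in $k$ yields, for infinitely many $\nu$, a homomorphism $A\to K_\nu$ which takes $(X,x,y)$ to $(X_\nu,x_\nu,y_\nu)$. Apply Lemma~\ref{lem-spec} to the localization of $A$ at the kernel, and extend scalars to $K_\nu$. We find that $[x_\nu]=[y_\nu]$, a contradiction.
\end{proof}

\section{Nonvanishing Results}\label{sec-nonvan}

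The last section is devoted to Theorem~\ref{thm-examples}. We divide a hypersurface over a discretely valued field into two regions, separated by a band in which every closed point has degree divisible by $\ell$. The degree of a cycle in one region is then an invariant modulo $\ell$.

Until the final proof, $K$ is complete with respect to a discrete valuation, with ring of integers $R$, uniformizer $\pi$ and residue field $\kappa$. We extend the valuation to finite extensions, keeping $\val(\pi)=1$. The valuation of a vector is the least valuation of its entries.

Write the coordinates of $\PP^n$ as $(s:v)$, with $v=(v_1,\dots,v_n)$. For a closed point $z=(s:v)$ put
\begin{equation}
\rho(z)=\val(v)-\val(s)\in\QQ\cup\{\pm\infty\}.
\end{equation}
Then $\rho(z)>0$ exactly when $z$ specializes to the point $o=(1:0)$ of $\PP^n_\kappa$.

\begin{prop}\label{prop-invariant}
Let $X\subset\PP^n_K$ be closed, and let $\ell$ be a prime. Suppose that $\ell$ divides $\deg(z)$ for every closed point $z\in X$ with $0<\rho(z)<1$. Then
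\begin{equation}
\phi\Bigl(\sum_z n_z z\Bigr)=\sum_{\rho(z)>0}n_z\deg(z)
\end{equation}
defines a homomorphism $\phi:\CH_0(X)\to\ZZ/\ell$.
\end{prop}

\begin{proof}
Let $f:C\to X$ be the normalization of an integral curve in $X$, and let $h\in K(C)^*$. We must show that $\ell$ divides
\begin{equation}
N=\sum_{\rho(f(c))>0}\ord_c(h)\deg(c).
\end{equation}

By resolution for two-dimensional excellent schemes, $C$ has a regular projective model $\cC$ over $R$ such that $f$ extends to $\cC\to\PP^n_R$, and such that the union of the special fiber and the closure of $\dv(h)$ has simple normal crossings support. After blowing up the isolated points of $f^{-1}(o)$, we may assume that this set is a union of components of the special fiber. Write the special fiber as
\begin{equation}
\sum_Y m_YY=Z+Z',
\end{equation}
where $Z$ consists of the components which map to $o$.

The closure of a point $c$ in the support of $\dv(h)$ meets only one component. Its intersection number with $Z$ is $\deg(c)$ if $\rho(f(c))>0$, and is $0$ otherwise. Since $Z$ has degree zero against a principal divisor, we get $N=-Z\cdot V$, where $V$ is the vertical part of the divisor of $h$ on $\cC$. For a component $Y$ of $Z$ we have $Z\cdot Y=-Z'\cdot Y$. It follows that $N$ is an integer combination of the numbers
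\begin{equation}\label{eq-nodes}
m_Y[\kappa(p):\kappa],\qquad p\in Z\cap Z',\quad p\in Y.
\end{equation}

Fix such a point $p$, lying on $Y\subset Z$ and on $Y'\subset Z'$, and let $y$ and $y'$ be local equations of these components. For $b\geq 1$, the equation $y'=y^b$ defines a regular horizontal curve through $p$. Its generic point $c_b\in C$ has degree
\begin{equation}\label{eq-degree}
\deg(c_b)=[\kappa(p):\kappa]\,(m_Y+b\,m_{Y'}).
\end{equation}
The functions $v_j/s$ are regular at $p$ and vanish there. Since $Y'$ does not map to $o$, one of them has finite order $w$ at $p$ along $Y'$. For $b>w$ it has order $w$ along the curve $y'=y^b$ as well. Hence
\begin{equation}
0<\rho(f(c_b))\leq\frac{w}{m_Y+b\,m_{Y'}}<1.
\end{equation}
By hypothesis, $\ell$ divides (\ref{eq-degree}) for every $b>w$. So $\ell$ divides both of the numbers (\ref{eq-nodes}) attached to $p$, and therefore it divides $N$.
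\end{proof}

\begin{defn}
A form over a field is \emph{$\ell$-anisotropic} if it has no nontrivial zero over any finite extension of degree prime to $\ell$.
\end{defn}

If a form is $\ell$-anisotropic over a field $E$, then it is $\ell$-anisotropic over every subfield $E_0$ containing its coefficients. Indeed, if $L_0/E_0$ has degree prime to $\ell$, then some residue field of $L_0\otimes_{E_0}E$ has degree prime to $\ell$ over $E$.

\begin{lem}\label{lem-aniso}
Let $e>1$ be a power of $\ell$. Let $g_0$ be a form of degree $e$ in $\nu$ variables over $R$ whose reduction is $\ell$-anisotropic over $\kappa$. Define a form in $e\nu$ variables by
\begin{equation}
g(v)=\sum_{a=0}^{e-1}\pi^ag_0(v^{(a)}),\qquad v=(v^{(0)},\dots,v^{(e-1)}).
\end{equation}
If $L/K$ is finite of degree prime to $\ell$ and $v\in L^{e\nu}$ is nonzero, then
\begin{equation}\label{eq-aniso}
\val(g(v))\leq e\val(v)+e-1.
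\end{equation}
In particular $g$ is $\ell$-anisotropic.
\end{lem}

\begin{proof}
The residue degree and the ramification index $\epsilon$ of $L/K$ are prime to $\ell$. By the first fact, a nonzero term of the sum has valuation $a+e\val(v^{(a)})$. Multiplied by $\epsilon$, this is an integer congruent to $a\epsilon$ modulo $e$. By the second fact, the nonzero terms therefore have distinct valuations. So $\val(g(v))$ is the least of them, which gives (\ref{eq-aniso}).
\end{proof}

Starting from the form $v^e$ over $k$ and applying the lemma $i$ times, we obtain an $\ell$-anisotropic form of degree $e$ in $e^i$ variables over $k(t_1,\dots,t_i)$. It defines a hypersurface with $n=e^i-1$ and no zero-cycle of degree $1$, as asserted in Section~\ref{sec-sum}.

\begin{proof}[Proof of Theorem~\ref{thm-examples}]
Choose a discrete valuation on $K$ with uniformizer $\pi\in K$, and let $\widehat K$ be the completion. In case (1), take $\pi=t_i$, and let $g_0$ be the form in $e^{i-1}$ variables over $k(t_1,\dots,t_{i-1})$ just constructed. In case (2), the residue field is finite, and we let $g_0$ be a lift to $K$ of the norm form of its extension of degree $e$. Lemma~\ref{lem-aniso} gives a form over $K$ in $e^i$, respectively $e^2$, variables. Set all but $n$ of the variables equal to zero, and call the result $g(v)$.

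Let $x=(1:0:\dots:0)$ and $y=(0:1:0:\dots:0)$. Define $X$ by the form
\begin{equation}
F=s^{d-e}g(v)+\pi^{2e}G(s,v),
\end{equation}
where $G$ has degree $d$, has coefficients in the valuation ring of $K$, and vanishes at $x$ and $y$. The forms $F$ obtained in this way are Zariski dense among all forms of degree $d$ vanishing at the two points. So we may choose $G$ such that $X$ is smooth.

Suppose that $z=(1:v)$ is a closed point of $X_{\widehat K}$ of degree prime to $\ell$, with $0<\rho(z)<1$. Then (\ref{eq-aniso}) gives $\val(g(v))<2e$, whereas $\val(\pi^{2e}G(1,v))\geq 2e$. This contradicts $F(z)=0$. Hence Proposition~\ref{prop-invariant} applies to $X_{\widehat K}$. Since $\phi([x]-[y])=1$, the class $[x]-[y]$ is nonzero modulo $\ell$ over $\widehat K$, and therefore also over $K$.
\end{proof}

\end{document}
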